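# Real potentials with no resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every odd dimension $d\ge3$ we construct nonzero, smooth, real-valued potentials, decaying with all derivatives faster than every exponential, whose resolvents have no poles. The potentials need have no symmetry: every bounded nonnegative function on a ball extends to a real resonance-free potential.

## 1. Introduction

Let $d\ge3$ be odd. Following Froese [6], call $V$ *super-exponentially decaying* if $e^{A|x|}V\in L^\infty(\mathbb R^d)$ for every $A$. Then $R_V(\lambda)=(-\Delta+V-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically to $\mathbb C$. Its poles are the *resonances*. We call $-\operatorname{Im}\lambda$ the *depth* of $\lambda$.

**Previous results.** Christiansen [2] found compactly supported complex potentials $e^{im\theta}V_1(\rho)V_2(x')$ with no resonances. Christiansen [3] and Autin [1] extended the construction. Autin allows super-exponentially decaying sums of functions of positive weight under a circle action. These examples depend on a rotation action and are necessarily non-real.

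For real potentials in odd dimensions $d\ge 3$, the known theorems go the other way. A nonzero real bounded potential with compact support has a resonance (Smith and Zworski [13]). A nonzero real smooth potential decaying like $\exp(-|x|^{1+\epsilon})$ has infinitely many (Sá Barreto and Zworski [10, 11], extending a result of Melrose). This is sometimes summarized by saying that $0$ is the only real super-exponentially decaying potential without resonances [8, §1]. We show that, with the definition above, there are many others.

**New results.** Put $\|W\|_{A,k}=\max_{|j|\le k}\sup_x e^{A|x|}|\partial^jW(x)|$.

**Theorem 1.** *Let $d\ge3$ be odd, let $V_0\in L^\infty_{\rm comp}(\mathbb R^d;\mathbb R)$, and suppose $A>0$ is not the depth of a resonance of $V_0$. Let $R,\delta>0$ and $k\in\mathbb N$. There is a real $W\in C^\infty(\mathbb R^d)$ such that:*

1. *$W=0$ for $|x|\le R$, $\|W\|_{A,k}<\delta$, and $\|W\|_{A',k'}<\infty$ for all $A',k'$.*
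2. *$V_0+W$ has no resonances of depth $\ge A$.*
3. *Its remaining resonances correspond, with multiplicity and within distance $\delta$, to the finitely many resonances of $V_0$ of depth $<A$.*

If $V_0\ge0$, there are no resonances of depth $\le0$, by positivity and Rellich's theorem. Taking $A$ small gives the following.

**Corollary 2.** *Every bounded nonnegative function on a ball in $\mathbb R^d$ is the restriction of a real super-exponentially decaying $V$ for which $R_V$ is entire. Smooth real resonance-free potentials approximate every nonnegative element of $C_c^\infty$ in the Schwartz topology.*

Thus, in odd dimensions, both the complex values and the symmetry in [2] can be removed. We give up compact support. By the theorems above this is unavoidable, and even the decay $\exp(-|x|^{1+\epsilon})$ is impossible for smooth real examples. We make no claim about even dimensions.

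**Method.** Section 3 shows that a real potential placed far away can act on the Fredholm determinant exactly like a rank-one perturbation whose coupling is a prescribed holomorphic function. Section 4 uses this to delete resonances, and Section 5 iterates.

## 2. Preliminaries

The free resolvent $G=G(\lambda)$ has kernel $G(x,y)=G(|x-y|)$, where
$$G(\tau)=e^{i\lambda\tau}\tau^{2-d}\,\Pi(i\lambda\tau)$$
and $\Pi$ is a real polynomial of degree $(d-3)/2$.

We use the bilinear pairing $\langle f,g\rangle=\int fg$, and $(f\otimes g)u=\langle g,u\rangle f$. We write $Z^\sharp(\lambda)=\overline{Z(-\bar\lambda)}$. The symbol $\doteq$ means equality up to a nowhere vanishing holomorphic factor.

The following facts are standard; see [5, Ch. 3, App. B, C], [6] and [12, Ch. 9].

* For depth $<A$, the operator $e^{-A|x|}Ge^{-A|x|}$ is holomorphic in the Schatten class $S_d$. Its operator norm is $O(1/|\lambda|)$ on smaller half-planes.
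* The function $D_V=\det_d(I+e^{A|x|}VGe^{-A|x|})$ is independent of $A$ and entire. Its zeros are the resonances, and we define multiplicity as the order of the zero. For real $V$, $D_V^\sharp=D_V$.
* There are finitely many zeros of depth $\le h$. They vary continuously with $V$ in the norm $\|\cdot\|_{2A,0}$, for $A>h$.
* For holomorphic $S_d$-valued families, $\det_d$ is multiplicative up to $\doteq$, and $\det_d(I+K+f\otimes g)\doteq\det_d(I+K)(1+\langle g,(I+K)^{-1}f\rangle)$. The map $K\mapsto\det_d(I+K)(I+K)^{-1}$ is holomorphic on $S_d$.

**Weights.** Given $\kappa\in[0,2]$ with $\kappa\ge-\operatorname{Im}\lambda$, put
$$\hat K=e^{-\kappa|x|}Ke^{-\kappa|x|},\qquad \hat f=e^{-\kappa|x|}f,\qquad \hat U=e^{2\kappa|x|}U$$
for operators, functions and potentials respectively. For sets $X,Y\subset\{|x|\le\rho\}$ with $\rho\ge1$,
$$\|1_X\hat G1_Y\|\le C\rho^C(1+|\lambda|)^{-1}\sup_{x\in X,\,y\in Y}e^{\kappa(|x-y|-|x|-|y|)}.\tag{1}$$
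To see this, cut the sets into unit cubes, write $G=\int_0^\infty e^{i\lambda t}\frac{\sin t\sqrt{-\Delta}}{\sqrt{-\Delta}}\,dt$, use the strong Huygens principle, and integrate by parts once. Also,
$$|x-y|-|x|-|y|\le-\min(|x|,|y|)\quad\text{if }\angle(x,y)\le60^\circ.\tag{2}$$

**Eliminating a potential.** Let $K$ be a bounded operator on $L^2$ of a bounded set, symmetric for the pairing. If $I+UK$ is invertible, put $K^U=K(I+UK)^{-1}$. Then
$$I+(U+U')K=(I+U'K^U)(I+UK),\qquad K^{U+U'}=(K^U)^{U'}.$$
Set $\tilde f=(I+KU)^{-1}f$ and $c=-\langle f,U\tilde f\rangle$. Then
$$(K-zf\otimes f)^U=K^U-\frac{z}{1+cz}\,\tilde f\otimes\tilde f,\tag{3}$$
and the left side exists exactly when $1+cz\ne0$.

It is convenient to adjoin a point $*$, with $K(x,*)=K(*,x)=f(x)$ and $K(*,*)=U(*)=0$. Then $\tilde f=K^U(\cdot,*)$ and $c=K^U(*,*)$.

From now on $V$ is real, bounded and compactly supported in an open ball $\mathbb B=\{|x|<R\}$.

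**Stability.** Suppose $W$ is compactly supported and vanishes on $\mathbb B$. Where $G^W$ exists, $D_{V+W}\doteq\det_d(I+VG^W)$. The range of $G^W-G$ consists of solutions of the Helmholtz equation in $\mathbb B$. Hence, by interior regularity, smallness of $G^W-G$ on $L^2(\mathbb B)$ implies that $\det_d(I+VG^W)$ is close to $D_V$, locally uniformly in $\lambda$. By (1), it is also nonzero for large $|\lambda|$ with depth bounded above. Rouché's theorem therefore applies.

Finally, put $e_\lambda(y)=e^{i\lambda y_1}$ and define the entire function
$$J_V=-D_V\,\langle e_\lambda,V(I+GV)^{-1}e_\lambda\rangle .$$
Part (a) of the next lemma is a form of the generic simplicity theorem of Klopp and Zworski [9].

**Lemma 3.** *(a) The zeros of $D_V$ in any bounded set can be made simple by an arbitrarily small real perturbation in $C_c^\infty(O)$, where $O$ is any ball disjoint from $\mathbb B$.*

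*(b) If $\lambda_0\neq0$ is a simple zero, then $J_V(\lambda_0)\ne0$ after a rotation of coordinates.*

*Proof.* (a) Work in a disc with no zeros on its boundary. In a small neighbourhood of $0$, choose a perturbation maximizing the number of distinct zeros, and include it in $V$. Then a zero $\lambda_0$ of order $m$ does not split under a further small perturbation $t_1W_1+t_2W_2$. It moves to a point $\lambda(t)$, smooth in $t$.

Take $W_1,W_2$ with disjoint supports. Modulo holomorphic functions, at $t=0$,

* $\partial_{t_j}\log D$ is the trace of $W_j$ times the principal part of $R_V$;
* $\partial_{t_1}\partial_{t_2}\log D=-\iint W_1(x)W_2(y)R_V(x,y)^2$.

Compare these with the derivatives of $m\log(\lambda-\lambda(t))$. It follows that $R_V$ has at most a simple pole on $O\times O$, and that its residue $r$ satisfies $m\,r(x,y)^2=r(x,x)r(y,y)$. If $m>1$, letting $y\to x$ gives $r\equiv0$.

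But the leading Laurent coefficient of $R_V$ at $\lambda_0$ is a nonzero finite-rank kernel annihilated by $-\Delta+V-\lambda_0^2$ in each variable. By unique continuation it cannot vanish on $O\times O$. So $m=1$.

(b) The residue of $V(I+GV)^{-1}$ is a nonzero multiple of $\psi\otimes\psi$, where $\psi=-VG\psi\ne0$. Suppose $\int\psi(y)e^{i\lambda_0\omega\cdot y}dy=0$ for every unit vector $\omega$. Expansion in spherical harmonics gives $G\psi=0$ outside $\mathbb B$. Unique continuation then gives $\psi=0$, a contradiction. ∎

## 3. Simulating a rank-one perturbation

Fix $k$. Let $\sigma>0$ be sufficiently small, **depending only on $d$ and $k$**, and put $\vartheta=\sigma^{12}$. Fix $\lambda_0=a-i$ with $a\ge0$, and set $\Lambda=|\lambda_0|$ and
$$\Omega=\{\lambda:\ \big||\operatorname{Re}\lambda|-a\big|\le\sigma,\ \ 1-\sigma^5\le-\operatorname{Im}\lambda\le1+\vartheta\}.$$
Given $\rho_1$, put $\rho_{n+1}=\sigma^{-6}\rho_n$, $s_n=20\rho_n$ and $\gamma_s(u)=e^{s(iu-u^2)}$. Let $\mu$ be a complex measure of total variation at most $1$ on $\{|\zeta-\lambda_0|\le\vartheta\}$. Define entire functions
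$$Z_n^+(\lambda)=\int\frac{\gamma_{s_n}(\lambda-\zeta)-\gamma_{s_{n+1}}(\lambda-\zeta)}{\lambda-\zeta}\,d\mu(\zeta),\qquad Z_n=Z_n^++(Z_n^+)^\sharp,\qquad Z=\sum_{n=1}^mZ_n .$$

**Proposition 4.** *Let $\delta>0$ and let $\rho_1$ be sufficiently large. For every $m$ and $\mu$ there is a real $W\in C_c^\infty(\{|x|>\rho_1/2\})$ with $\|W\|_{1,k}\le\delta$ and the following properties.*

*(a) Suppose $\lambda$ has depth $\le1+\vartheta$, and either $\lambda\notin\Omega$ or $|Z(\lambda)|\le\delta$. Then $G^W$ exists and $\|G^W-G\|_{L^2(\mathbb B)}\le C_{\mathbb B}\,\delta$.*

*(b) In $\Omega$ we have $D_{V+W}\doteq\mathcal D+Z\mathcal J$. Here $\mathcal D,\mathcal J$ are holomorphic, depend continuously on $\mu$ in total variation, and satisfy $|\mathcal D-D_V|+|\mathcal J-J_V|\le\delta$.*

The threshold for $\rho_1$ does not depend on $m$ or $\mu$, and (b) holds however large $Z$ is.

We will take $W=U_1+\dots+U_m$. Each $U_n$ has three parts:

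* a weak pair of opposite point scatterers;
* a *control*, which is nearly invisible to the earlier pieces and gives the pair the coupling $Z_n$;
* a *link*, which makes the next pair act only through this one.

### 3.1. Conventions and two tools

Fix $n$ and write $\rho=\rho_n$. A prime refers to level $n+1$. Constants $C,c>0$ depend only on $d$, while $\rho_1$ is large depending on $V,R,\lambda_0,\sigma$.

We write $X\lesssim Y$ for $X\le e^{C\sigma^6\rho}Y$. This absorbs powers of $\rho'$, the factors $e^{C\sqrt{\rho'}}$ and $e^{C\vartheta\rho'}$, and constants depending on $V,R,\lambda_0,\sigma$.

Write $\lambda=\lambda_0+\xi-i\eta$, so that the depth is $1+\eta$. Let $Q=\{|\xi|\le4\sigma,\ |\eta|\le2\sigma\}$. Since $\partial_s\gamma_s(u)=u(i-u)\gamma_s(u)$,
$$|Z_n^+|\lesssim\max_{s_n\le s\le s_{n+1}}e^{s(\eta+\eta^2-\xi^2/2)}\qquad(|\lambda|\le2\Lambda,\ |\eta|\le2\sigma).\tag{4}$$

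Define a difference operator and an associated functional by
$$\mathsf df(u)=100\Big(f(u)-f\big(u+\tfrac1{100\Lambda}\big)\Big),\qquad [f]_N=(\mathsf d^Nf)(0).$$
This functional has total variation $200^N$. Also $[e^{-i\lambda u}]_N=q^N$, where $q=100(1-e^{-i\lambda/(100\Lambda)})$. On $Q$ we have $0.99\le|q|\le1.01$.

Define also a low-pass filter
$$g(t)=\frac{\sin(2a_*t)}{\pi t}\,e^{-t^2/(\sigma\rho)}\,1_{|t|\le\sigma\rho},\qquad a_*=a+\Lambda/20 .$$

**Lemma 5.** *In (a) and (b), let $f$ be holomorphic on $|u|\le11N/\Lambda$.*

*(a) If $|f(u)|\le e^{\nu\Lambda|u|}$ with $0.1\le\nu\le2$, then $|[f]_N|\le3\sqrt N\,(\nu e^{\nu/100})^N$.*

*(b) If $|f-1|\le\omega$ and $\lambda\in Q$, then $[e^{-i\lambda u}f]_N=q^N(1+O(\omega))$.*

*(c) Let $\psi,f$ be holomorphic on $|t|\le2\sigma\rho$, with $|f|\le1$, $\psi$ real on the real axis, and $d\psi/dt=1+O(\sigma)$. For real $x$,*
$$\int g\,e^{2ix\psi}f\,dt=O(e^{-c\sigma\rho})+\begin{cases}e^{2ix\psi(0)}f(0),&|x|\le a+4\sigma,\\0,&|x|\ge a+\Lambda/10.\end{cases}$$

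*Proof.* (a) We have $|[f]_N|\le\Lambda^{-N}\sup|f^{(N)}|$, with the supremum over $[0,N/(100\Lambda)]$. Apply Cauchy's estimate with radius $N/(\nu\Lambda)$.

(b) Use the identity $\mathsf d(e^{-i\lambda u}f)=e^{-i\lambda u}(q+e^{-i\lambda/(100\Lambda)}\mathsf d)f$, the binomial theorem, and the bound $|[f-1]_j|\le\omega\, j!\,(10N)^{-j}$ for $j\le N$.

(c) Split the sine into exponentials, taking principal values at $0$. The modulus of $e^{2i(x\psi\pm a_*t)}$ is
$$\exp\big(-2\,[x(1+O(\sigma))\pm a_*]\operatorname{Im}t\big).$$
The bracket has constant sign and modulus at least $1/25$. Move each integral, in the direction of decay, onto three sides of a rectangle of height $\sigma\rho/50$. There the integrand is $O(e^{-c\sigma\rho})$. The half residues at $0$ add in the first case and cancel in the second. ∎

### 3.2. The pair and the link

Coordinates after the third are zero in the following formulas. Put $b=\sqrt\rho$ and
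$$p_\pm=(-\rho,b\pm1,0),\qquad\alpha=e^{-(2+\sigma^4)\rho},$$
$$P_0=\alpha(\delta_{p_+}-\delta_{p_-}),\qquad F=G(\cdot,p_+)-G(\cdot,p_-).$$

The control and the link are carried by the points
$$X_\pm(r,v)=\big(r(1-v),\ b,\ \pm r\sqrt{v(2-v)}\big).$$
These points have the same distance $\tau$ from $p_+$ and from $p_-$. Let $\tau'$ be their distance from the midpoint of $p'_+$ and $p'_-$. Then
$$\tau^2=(r+\rho)^2+1-2r\rho v,\qquad \tau'^2=(r+\rho')^2+(b'-b)^2-2r\rho'v .$$

We replace $v$ by a coordinate $u$, in two ways:

| | coordinate | order $N$ | base values of $r$ |
|---|---|---|---|
| control | $u=2(r+\rho-\tau)$ | $N_c=\lceil\sigma^3\rho\rceil$ | $[2\rho,s_{n+1}]$ |
| link | $u=2r+\rho+\rho'-\tau-\tau'$ | $N_l=\lceil\sigma^2\rho\rceil$ | $3\rho$ |

In both cases $\partial_vu$ is comparable to $\rho$ near $v=0$. So $v$ is a holomorphic function of $(r,u)$ for $|u|\le12\sigma^2\rho$ and $r$ within $\rho/10$ of a base value, and
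$$v=O((1+|u|)/\rho).$$
At $v=0$ we have $\operatorname{Re}u<0$. Hence $v\ne0$ for $u\ge0$, and $v>0$ if $r$ is also real. For the link, when $|r-3\rho|\le2\sigma\rho$, differentiation gives
$$\tau=r+\rho-(\tfrac15+O(\sigma))u+O(1),\qquad \tau'=r+\rho'-(\tfrac45+O(\sigma))u+O(1).\tag{5}$$

For a function $f$ on $\mathbb R^d$, put $f^e(r,u)=\frac12(f(X_+)+f(X_-))$. If $f$ continues holomorphically, then $f^e$ is holomorphic in $u$, because it is even in the square root.

The **link** is the real measure
$$L(f)=2^{N_l}\int e^{-2r}g(r-3\rho)\,[f^e(r,\cdot)]_{N_l}\,dr .$$
Put $\ell=L\big(G(\cdot,p_+)F'\big)$. For $\lambda\in Q$,
$$F'(X_\pm)=2i\lambda\,\frac{b'-b}{\tau'}\,G(\tau')(1+o(1)).$$
Therefore, for $|r-3\rho|\le2\sigma\rho$ and $|u|\le12\sigma^2\rho$,
$$G(X_\pm,p_+)F'(X_\pm)=c_\rho(\lambda)\,e^{i\lambda(2r+\rho+\rho'-u)}(1+O(\sigma)),$$
where $\log|c_\rho|=o(\rho)$. Lemma 5(b) and (c) give
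$$|\ell|=|2q|^{N_l}\exp\big((1+\eta)(\rho+\rho')+6\eta\rho+o(\rho)\big)\quad\text{on }Q.$$

Define $\sharp$-invariant entire functions $\beta_n$, and normalized fields $f_n$, by
$$\beta_1=F_1(0),\qquad\beta'=\alpha\ell\beta,\qquad f=F/\beta .$$
On $Q$, the quantity $\log|\beta|-(1+\eta)\rho$ is $o(\rho_1)$ at level $1$. Passing to the next level adds
$$N_l\log|2q|+8\eta\rho-\sigma^4\rho+o(\rho).$$
By induction,
$$\big|\log|\beta|-(1+\eta)\rho\big|\le2\sigma^6\rho\ \text{ on }Q,\qquad \frac{e^{(1+\eta)\rho'}}{|\beta'|}\le1.98^{-N_l}e^{2\sigma^4\rho}\ \text{ on }\Omega.\tag{6}$$
Moreover $f_1\to e_\lambda$ uniformly on $\mathbb B\times\Omega$ as $\rho_1\to\infty$.

### 3.3. The control

For a real function $w$ supported in $[2\rho,s_{n+1}]$, the **control** is the measure
$$\Gamma(f)=\int e^{-2r}(g*w)(r)\,[\tau^{2d-4}f^e(r,\cdot)]_{N_c}\,dr .$$
Put $\theta=\Gamma\big(G(\cdot,p_+)^2\big)$.

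**Lemma 6.** *There is a $w$, depending continuously on $\mu$, with $\|w\|_{L^1}\lesssim e^{2\sigma^4\rho}1.02^{N_c}$ and*
$$\theta=1_{|\xi|\le\sigma}\,\frac{Z_n}{\alpha^2\beta^2}+O\big(e^{2(1+\eta)\rho-c\sigma^2\rho}\big)$$
*for $-\sigma\le\eta\le\vartheta$ and $0\le\operatorname{Re}\lambda\le a+\Lambda/10$.*

*Proof.* Write $\Pi(x)^2=\sum c_jx^j$ and $\mathcal P=\sum c_j2^{-j}\lambda^j\partial_\lambda^j$. Then $\tau^{2d-4}G(\tau)^2=\mathcal Pe^{2i\lambda\tau}$. Since $2\tau=2r+2\rho-u$, we have exactly
$$\theta=\mathcal P\big(q^{N_c}e^{2i\lambda\rho}\,I_g\,I_w\big),\qquad I_w(\lambda):=\int w(r)e^{2i(\lambda+i)r}dr.\tag{7}$$

*Inverting $\mathcal P$.* Solve the regular linear equation $\mathcal PH_0=Z_n^+/(\alpha^2\beta^2)$ on $Q$, with zero Cauchy data at $\lambda_0+2i\sigma$. For $d=3$ this is division by a constant.

The majorant of the right side given by (4) and (6) increases with $\eta$. Use variation of constants along the top side of $Q$, and then vertically. For $H=q^{-N_c}e^{-2i\lambda\rho}H_0$ this gives
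$$|H|\lesssim e^{2\sigma^4\rho}1.02^{N_c}\Big(\max_{s_n\le s\le s_{n+1}}e^{s(\eta+\eta^2-\xi^2/2)-4\eta\rho}+e^{-30\sigma\rho}\Big).\tag{8}$$

*Choice of $w$.* Set $w=w^++\overline{w^+}$, where
$$w^+(r)=\frac{1_{[2\rho,s_{n+1}]}(r)}\pi\int_{-4\sigma}^{4\sigma}H(\lambda_0+\xi_*)\,e^{-2i(a+\xi_*)r}\,d\xi_* .$$
The $L^1$ bound follows from (8). Integrating in $r$ gives
$$I_{w^+}(\lambda)=\frac1{2\pi i}\int_{\lambda_0-4\sigma}^{\lambda_0+4\sigma}H(\lambda_*)\,\frac{e^{2i(\lambda-\lambda_*)s_{n+1}}-e^{4i(\lambda-\lambda_*)\rho}}{\lambda-\lambda_*}\,d\lambda_* .$$

Let $-3\sigma/2\le\eta\le2\vartheta$. Move the first term to the lower half of $\partial Q$ and the second to the upper half. By (8), on the new contours $H$ times the exponential is at most
$$e^{4\eta\rho+C\sigma^3\rho}\big(e^{-10\rho(|\eta_*|+\xi_*^2)}+e^{-20\sigma\rho}\big).$$
Collecting the residue, we get
$$I_{w^+}=H+O(e^{4\eta\rho-c\sigma^2\rho})\qquad\text{for }|\xi|\le2\sigma .$$

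For $|\xi|\ge\sigma/2$, first discard the range $|\xi_*|\ge\sigma/4$. This changes $w^+$ by $O(e^{-c\sigma^2\rho})$. Then deform in the narrower rectangle. There is no residue, so $I_{w^+}=O(e^{4\eta\rho-c\sigma^2\rho})$.

*Conclusion.* We have $|I_g|\lesssim e^{2\sigma|\eta|\rho}$ everywhere, and $I_g=1+O(e^{-c\sigma\rho})$ on $Q$ by Lemma 5(c). Insert these estimates in (7) and use Cauchy's inequalities for $\mathcal P$. This proves the stated formula for $w^+$ and $Z_n^+$, for both signs of $\operatorname{Re}\lambda$.

The profile $\overline{w^+}$ contributes the $\sharp$-reflection. For $\operatorname{Re}\lambda\ge0$ we have $|\operatorname{Re}\lambda+a|\ge|\xi|$. If $|\operatorname{Re}\lambda+a|>\sigma\ge|\xi|$, then $(Z_n^+)^\sharp/(\alpha^2\beta^2)$ lies within the stated error, by (4). Adding the two contributions proves the lemma. ∎

### 3.4. Eliminating one level

Choose a real $\chi\in C_c^\infty(\{|x|<1\})$ with integral $1$ whose moments of orders $1,\dots,\lceil\sigma^{-5}\rceil$ vanish. Put $\varepsilon=e^{-\sigma^6\rho}$, $\chi_\varepsilon=\varepsilon^{-d}\chi(\cdot/\varepsilon)$, and
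$$P=P_0*\chi_\varepsilon,\qquad M=(L+\Gamma)*\chi_\varepsilon,\qquad U=U_n=P+M .$$

Points $x\in\operatorname{supp}M$ satisfy
$$\rho\le|x|\le21\rho',\qquad|x_2-b|\le\varepsilon,\qquad|x_3|\le|x|/\sqrt\Lambda,$$
and lie within $30^\circ$ of the positive $x_1$-axis. Furthermore,
$$|M|\le e^{-2|x|+C\sigma^2\rho},\qquad|P|\lesssim e^{-2|x|-\sigma^4\rho},\qquad\|U\|_{1,k}\le e^{-\rho/2}.\tag{9}$$
The last bound is the only place where $\sigma$ depends on $k$.

Let $Y_1=\mathbb B$ and $Y_{n+1}=Y_n\cup\operatorname{supp}U_n$. The sets $Y=Y_n$, $\operatorname{supp}P$ and $\operatorname{supp}M$ are at distance greater than $1$ from each other. Every $y\in Y$ satisfies $|y_3|\le R+|y|/\sqrt\Lambda$. Either $|y|\le2\sigma^6\rho$, or $y$ lies in the $30^\circ$ cone.

Hats now refer to $\kappa=\max(-\operatorname{Im}\lambda,\,1-\sigma)$.

**Lemma 7.** *Let $\lambda$ have depth $\le1+\vartheta$. Let $K=G+E'$ be symmetric on $L^2(Y')$, with $\|\hat E'\|\le e^{-\sigma^5\rho'}$. Then the left sides below exist, and on $L^2(Y)$*
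$$K^U=G+E\qquad\text{if }\lambda\notin\Omega,$$
$$(K-zf'\otimes f')^U=G-(z+Z_n)f\otimes f+E\qquad\text{if }\lambda\in\Omega,\ |z|\le e^{\sigma^5\rho},$$
*where in each case $\|\hat E\|\le e^{-\sigma^5\rho}$.*

*Proof.* By conjugation we may assume $\operatorname{Re}\lambda\ge0$. If $\lambda\in\Omega$, adjoin the point $*$, of weight $1$, and extend $K$ and $G$ by $G(\cdot,*)=f'$ and $G(*,*)=0$. **Throughout this proof, $O(\cdot)$ for kernels, fields and operators refers to their hatted versions.**

*Step 1: eliminating $M$.* By (1) and (2), $\hat G$ has norm $\lesssim e^{-\kappa\rho}$ on $L^2(\operatorname{supp}M)$. Also $\|\hat E'\|\le e^{-\rho/\sigma}$. By (9), the Neumann series converges and gives
$$K^M=G-B+O(e^{-\rho/2}),\qquad B(y,y')=\int M(x)\,G(x,y)\,G(x,y')\,dx .$$
We estimate $B$ on $Y\cup\operatorname{supp}P\cup\{*\}$.

*Step 2: small depth or high frequency.* If the depth is at most $1-\sigma$, or if $|\lambda|\ge e^{\sigma^{3/2}\rho}$, then (1) and (9) give $B=O(e^{-\sigma^{3/2}\rho})$.

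Suppose neither holds. If $y\in Y$ and $|y|>\sigma\rho$, then (2) gives $G(x,y)=O(e^{-\sigma\rho/2})$ for $x\in\operatorname{supp}M$. So $B(y,\cdot)=O(e^{-\sigma\rho/3})$, and from now on we may ignore such $y$.

Let $\operatorname{Re}\lambda\ge a+\Lambda/10$. Fix a base value $r_0$, a node $u$ of the difference functional, and a sign in $X=X_\pm$. Mollification only shifts $y,y'$ by at most $\varepsilon$. For $|r-r_0|\le\rho/10$, the analytic continuation of $|X-y|-r$ is a constant plus $O(\sigma\rho)$. Hence
$$\psi(t)=\tfrac12\big(|X-y|+|X-y'|\big)\big|_{r=r_0+t}$$
satisfies the hypotheses of Lemma 5(c). Apply that lemma with $x=\operatorname{Re}\lambda$. The remaining weighted amplitude, summed over the nodes and integrated over the base values, is at most $e^{C\sigma^{3/2}\rho}$. Thus $B=O(e^{-c\sigma\rho})$.

In all three cases $\|\hat P\|_\infty\lesssim e^{-\sigma^4\rho}$ and $\|\hat K^M\|\lesssim1$. A second Neumann series gives $K^U=G+O(e^{-\sigma^4\rho/2})$, as required.

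*Step 3: the remaining $\lambda$.* Now $\kappa=1+\eta$ and $|\lambda|\le1.11\Lambda$. Between separated sets, derivatives of $G$ of any fixed order satisfy the same exponential bounds as $G$. By Taylor's formula and the moment conditions, replacing $M$ by $L+\Gamma$ therefore changes $B$ by $O(e^{-\sigma\rho/2})$.

Let $y\in Y$ with $|y|\le\sigma\rho$, let $r$ be real, and let $|u|\le11N/\Lambda$. Then $v=O(\sigma^2/\Lambda)$, so
$$|X_\pm(r,v)-y|-|X_\pm(r,0)-y|=O\big(|v||y|+|v|^{1/2}|y_3|\big)=O(\sigma|y|/\Lambda+R).$$
This costs a factor $\lesssim e^{C\sigma|y|}$ in $G$. That factor is $\lesssim1$ if $|y|\le2\sigma^6\rho$, and is compensated by (2) otherwise. Thus
$$|G(X_\pm,y)|\lesssim e^{\kappa(r+|y|)},$$
with no growth in $u$.

The growth in $u$ of $G(X_\pm,p_\pm)$ and $F'(X_\pm)$ is given by $\tau=r+\rho-u/2$ for the control, and by (5) for the link. Apply Lemma 5(a), together with (6) and the $L^1$ bound of Lemma 6. Up to factors $e^{C\sigma^4\rho}$, the contributions to $\hat B$ are bounded as follows. In the last two rows $\lambda\in\Omega$, so $|\lambda|=\Lambda(1+O(\sigma))$.

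| measure | arguments | $\nu$ | bound |
|---|---|---|---|
| $\Gamma$ | $(y,y')$, $(y,p_\pm)$ | $0.56$ | $(1.02\cdot0.57)^{N_c}$ |
| $L$ | any two of $y,y',p_\pm$ | $0.46$ | $(2\cdot0.47)^{N_l}$ |
| $L$ | $(y,*)$ | $0.81$ | $(2\cdot0.82/1.98)^{N_l}$ |
| $L$ | $(*,*)$ | $1.61$ | $(2\cdot1.64/1.98^2)^{N_l}$ |

All four bases are less than $1$.

By (6), $f'=O(e^{-c\sigma^2\rho})$ on $Y'$. The measure $\hat\Gamma$ has total variation at most $e^{C\sigma^3\rho}$. So every contribution of $\Gamma$ involving $*$ is also small.

Two contributions remain. The control gives $\theta$ at each of the four pairs formed from $p_\pm$. The link gives $\ell/\beta'=1/(\alpha\beta)$ at $(p_\pm,*)$. Hence, modulo $O(e^{-c\sigma^3\rho})$,
$$\begin{gathered}B(y,y')=B(y,p_\pm)=B(y,*)=B(*,*)=0,\\ B(p_\pm,p_\pm)=B(p_\pm,p_\mp)=\theta,\qquad B(p_\pm,*)=\frac1{\alpha\beta}.\end{gathered}\tag{10}$$
The nonzero entries in (10) are $O(e^{3\sigma^4\rho})$, by (4), (6) and Lemma 6.

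*Step 4: eliminating $P$.* On $\operatorname{supp}P$, estimate (1) gives $K^M=-B+O(e^{-\rho/2})$. The kernel $B$ is smooth in variables near $p_\pm$, and its derivatives of any fixed order are $O(e^{C\sigma^2\rho})$. Between such kernels we may again replace $P$ by $P_0$, with error $O(e^{-c\sigma\rho})$.

The measure $L+\Gamma$ lies in the hyperplane equidistant from $p_+$ and $p_-$. Hence $B(\cdot,p_+)=B(\cdot,p_-)+O(e^{-\sigma\rho/2})$. The two masses of $P_0$ are opposite, so
$$BPB=O(e^{-c\sigma\rho}).$$
Consequently $I+PK^M$ is invertible on $L^2(\operatorname{supp}P)$, with inverse $I+PB+O(e^{-c\sigma\rho})$. On $Y\cup\{*\}$ this yields
$$K^U=(G-B)-(G-B)(P_0+P_0BP_0)(G-B)+O(e^{-c\sigma\rho}).$$

Insert (10), and use that $GP_0G=O(e^{-\sigma^4\rho/2})$ on $Y$. We obtain
$$K^U|_{Y\times Y}=G-\alpha^2\theta\,F\otimes F+O(e^{-\sigma^4\rho/2}),$$
$$K^U(\cdot,*)=f+O(e^{-c\sigma^3\rho}),\qquad K^U(*,*)=O(e^{-c\sigma^3\rho}).$$
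By Lemma 6,
$$\alpha^2\theta\, F\otimes F=1_{|\xi|\le\sigma}Z_n\,f\otimes f+O(e^{-c\sigma^2\rho}).$$
By (6), $\|\hat f\|_{L^2(Y)}\lesssim1$ when $|\xi|\le\sigma$.

If $\lambda\notin\Omega$ and $|\xi|\le\sigma$, then $\eta<-\sigma^5$, so $|Z_n|\lesssim e^{-19\sigma^5\rho}$ by (4). This proves the first assertion. For $\lambda\in\Omega$, formula (3) proves the second. ∎

### 3.5. Proof of Proposition 4

Take $W=U_1+\dots+U_m$. The norm bound follows from (9). For $\lambda\notin\Omega$, apply Lemma 7 for $n=m,\dots,1$ to get (a).

Let $\lambda\in\Omega$, and put
$$K_t=G-(t-Z)\,f_{m+1}\otimes f_{m+1},$$
so that $K_Z=G$. For $|t|\le\rho_1$, apply Lemma 7 for $n=m,\dots,1$. At level $n$ the coefficient is $z=t-\sum_{j\le n}Z_j$. By (4) it satisfies $|z|\le e^{\sigma^5\rho_n}$. Hence, on $L^2(\mathbb B)$,
$$K_t^W=G-t\,f_1\otimes f_1+o(1)\qquad(|t|\le\rho_1).\tag{11}$$
Here and below, $o(1)$ refers to $\rho_1\to\infty$ and is uniform in $m,\mu,\lambda,t$. Taking $t=Z$ when $|Z|\le\delta$ completes the proof of (a).

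By (3),
$$K_t^W=K_0^W-\frac t{1+c_0t}\,\tilde f\otimes\tilde f,$$
where $c_0$ and $\tilde f$ are holomorphic in $\lambda$. This exists for all $|t|\le\rho_1$, so $|c_0|<1/\rho_1$. Comparing $t=0$ and $t=1$ in (11) gives $\tilde f\otimes\tilde f=e_\lambda\otimes e_\lambda+o(1)$ on $L^2(\mathbb B)$.

Define
$$\mathcal D=\det\nolimits_d(I+VK_0^W),\qquad \mathcal J=\mathcal D\cdot\big(c_0-\langle\tilde f,V(I+K_0^WV)^{-1}\tilde f\rangle\big).$$
The bracket is $K_0^{W+V}(*,*)$, with $*$ attached through $f_{m+1}$. Since $G=K_0-Zf_{m+1}\otimes f_{m+1}$, the determinant identities of Section 2 give
$$D_{V+W}\doteq\mathcal D+Z\mathcal J,$$
with no restriction on the size of $Z$.

The range of $K_0^W-G$ consists of Helmholtz solutions in $\mathbb B$. So (11) gives $V(K_0^W-G)\to0$ in $S_d$. It follows that $\mathcal D\to D_V$ and $\mathcal J\to J_V$. Finally, $W$ and $Z$ are continuous in $\mu$, hence so are $\mathcal D$ and $\mathcal J$. ∎

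## 4. Deleting resonances

We say that something can be achieved by *admissible perturbations* if it can be achieved by a real $W\in C_c^\infty$ that is supported arbitrarily far away and has $\|W\|_{1,k}$ arbitrarily small.

### 4.1. Resonances off the imaginary axis

**Lemma 8.** *Let $\lambda_0=a-i$, with $a>0$, be a simple zero of $D_V$. Suppose $h\in(1,1+\vartheta/2)$ is not the depth of a zero. By admissible perturbations, the zeros of $D_{V+W}$ of depth $\le h$ can be made arbitrarily close, with multiplicity, to those of $D_V$ with $\lambda_0$ and $-\bar\lambda_0$ deleted.*

*Proof.* We combine Runge's pole pushing with a fixed point argument. By Lemma 3(b), assume $J_V(\lambda_0)\ne0$.

Join $\lambda_0$ to a point $\lambda_1$ of depth $>h$ by an arc in $\{|\lambda-\lambda_0|<\vartheta,\ \operatorname{Re}\lambda>0\}$. Choose the arc to avoid the zeros of $J_V$ and the other zeros of $D_V$. Take smooth Jordan domains $T_0\Subset T\Subset T_1$ containing the arc, with $\overline{T_1}$ in the same region and avoiding the same zeros. Let
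$$\mathcal C=\{\varphi\text{ holomorphic on }T_1:\ |\varphi-D_V/J_V|\le\delta_0\}.$$
This set is convex, and compact for locally uniform convergence. Fix $\delta_0$ so small that each $\varphi\in\mathcal C$ has exactly one zero $\lambda_\varphi$ in $\overline T$, which is simple and lies in a fixed small closed disc in $T_0$.

Now fix a small $\delta$, and then $\rho_1$, in Proposition 4. We require $\mathcal J\ne0$ and $|\mathcal D/\mathcal J-D_V/J_V|\le\delta_0/2$ on $T_1$. Next we choose a small $\omega>0$, and finally a large $m$.

*The desired coupling.* By Runge's theorem, $\log\frac{\lambda-\lambda_\varphi}{\lambda-\lambda_1}$ can be approximated within $\omega$ outside $T_0$ by a polynomial in $1/(\lambda-\lambda_1)$. A partition of unity makes its coefficients continuous in $\lambda_\varphi$. Let $\Theta$ be the exponential of this polynomial.

Let $S$ be the principal part of $\varphi/\Theta$ at $\lambda_1$, and put $Z^*=-\Theta S$. Then $Z^*$ is holomorphic away from $\lambda_1$ and vanishes at infinity.

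The function $\varphi^\dagger=\varphi\cdot(\lambda-\lambda_1)/(\lambda-\lambda_\varphi)$ is holomorphic on $T_1$, and $\varphi/\Theta=\varphi^\dagger+O(\omega)$ on $T_1\setminus T_0$. Cauchy's formula on $\partial T_0$ gives
$$S=O(\omega)\quad\text{and}\quad Z^*=O(\omega)\qquad\text{outside }T.$$
By the maximum principle, $\varphi/\Theta-S=\varphi^\dagger+O(\omega)$ on $\overline T$. The only zero of $\varphi^\dagger$ there is $\lambda_1$. So for small $\omega$ there is $c_\omega>0$, independent of $\varphi$, such that
$$|\varphi+Z^*|=|\Theta|\,|\varphi/\Theta-S|\ge c_\omega\quad\text{on }\overline T\cap\{\text{depth}\le h\}.\tag{12}$$

*Realizing it.* Take $d\mu=Z^*(\zeta)\,d\zeta/(2\pi i)$ on $\partial T$. Its total variation is $O(\omega)$. Put
$$Z_0(\lambda)=\int\frac{1-\gamma_{s_1}(\lambda-\zeta)}{\lambda-\zeta}\,d\mu(\zeta).$$
Since $\rho_1$ is already fixed, $Z_0=O(\omega)$ on $\Omega$. We have
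$$Z_0+\sum_{n=1}^mZ_n^+=\frac1{2\pi i}\oint\frac{1-\gamma_{s_{m+1}}(\lambda-\zeta)}{\lambda-\zeta}\,Z^*(\zeta)\,d\zeta .$$
The kernel is entire in $\zeta$. We may therefore shrink the contour to a circle about $\lambda_1$ lying at depth $>h$. On this circle $\gamma_s(\lambda-\zeta)\to0$ as $s\to\infty$, for $\lambda\in\Omega$ of depth $\le h$. For these $\lambda$,
$$Z=Z^*-Z_0+(Z^*-Z_0)^\sharp+\epsilon_m,$$
where $\epsilon_m\to0$ uniformly in $\lambda$ and $\varphi$. Fix $m$ so that $|\epsilon_m|<\min(c_\omega,\delta/2)$.

*The fixed point.* Define
$$\Psi(\varphi)=\mathcal D/\mathcal J-Z_0+(Z^*-Z_0)^\sharp .$$
The last two terms are $O(\omega)$ on $T_1$, because $T_1$ is disjoint from its reflection. So for small $\omega$, $\Psi$ maps $\mathcal C$ continuously into itself. By the Schauder–Tychonoff theorem it has a fixed point $\varphi$.

For the corresponding $W$,
$$\mathcal D+Z\mathcal J=\mathcal J\cdot(\varphi+Z^*+\epsilon_m)\ne0\quad\text{on }\overline T\cap\{\text{depth}\le h\},$$
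by (12). Thus $D_{V+W}$ has no zeros there, nor in the reflected set.

At all other points of $\Omega$ of depth $\le h$ we have $|Z|\le\delta$, provided $\omega$ is small. Proposition 4(a) and the stability remark of Section 2 finish the proof. ∎

### 4.2. Resonances on the imaginary axis

We use two distant weak scatterers to trade an imaginary zero for finitely many non-imaginary ones. Froese and Herbst [7] studied the strings of resonances created by such scatterers in one dimension.

**Lemma 9.** *Let $-i$ be a simple zero of $D_V$ and let $1<h<1+\vartheta$. Suppose $D_V(-i\kappa)\ne0$ for $1<\kappa\le h$. Let $r\in(0,h-1)$ be small, with no zero of depth $1-r$. By admissible perturbations one can achieve $D_{V+W}(-i\kappa)\ne0$ for $1-r\le\kappa\le h$, while the zeros of depth $\le1-r$ stay arbitrarily close, with multiplicity, to those of $D_V$.*

*Proof.* Rotate so that $J_V(-i)\ne0$. Take $r$ so small that, for $|\kappa-1|\le r$, we have $J_V(-i\kappa)\ne0$ and $|D_V(-i\kappa)|\asymp|\kappa-1|$.

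Let $\rho\to\infty$. Put $x^1=(-\rho,0,\dots,0)$, $x^2=-x^1$, and $g_0=G(2\rho)|_{\lambda=-i}>0$. Define
$$\alpha_1=\pm\rho^{d/2-1}/g_0,\qquad\alpha_2=\pm\rho^{1-d/2}/g_0,\qquad W_j=\alpha_j\chi_\varepsilon(\cdot-x^j),\qquad W=W_1+W_2.$$
The common sign is chosen below. Here $\varepsilon=e^{-r\rho/(d+k)}$, and $\chi$ is a mollifier whose moments of orders $1,\dots,\lceil(d+k)/r\rceil$ vanish.

Then $\|W\|_{1,k}\to0$. For $\kappa=1-r$ we have $\|\hat W\|_\infty\le\rho^Ce^{-r\rho}$. So (1) and stability give the assertion about depth $\le1-r$.

*A point model.* Let $\lambda=-i\kappa$ with $1-r\le\kappa\le h$. Consider the following system for $(u,c_1,c_2)\in L^2(\mathbb B)\oplus\mathbb C^2$:
$$\begin{gathered}u+GVu+\sum_j\alpha_jc_jG(\cdot,x^j)=0,\\ c_i+(GVu)(x^i)+\alpha_jG(2\rho)c_j=0\qquad(j\ne i).\end{gathered}\tag{13}$$
Put $S_{ij}=-\langle G(\cdot,x^i),V(I+GV)^{-1}G(\cdot,x^j)\rangle$. The determinant of (13) is the real quantity
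$$\Phi=D_V\big[(1+\alpha_1S_{11})(1+\alpha_2S_{22})-\alpha_1\alpha_2(G(2\rho)+S_{12})^2\big].$$

On $\mathbb B$ we have $G(\cdot,x^1)=G(\rho)(e_\lambda+O(1/\rho))$. Also $G(\rho)^2\asymp\rho^{-(d-1)/2}G(2\rho)$. The only pole of $(I+GV)^{-1}$ on the segment is simple and of rank one. Hence $D_VS_{ij}=O(G(\rho)^2)$ and $D_V\det(S_{ij})=O(G(\rho)^4)$.

The function $X=G(2\rho)/g_0\asymp e^{2(\kappa-1)\rho}$ increases with $\kappa$ and equals $1$ at $\kappa=1$. We find
$$\Phi=D_V\,(1-X^2)\pm c_\rho(\kappa)\,\rho^{-1/2}XJ_V+O\big((X+X^2)/\rho\big),\qquad c_\rho\asymp1 .$$

For $\kappa\ge1+r$ the first term dominates. For $|\kappa-1|\le r$ the first term does not change sign, since both of its factors change sign at $\kappa=1$. Choose $\pm$ so that the second term has that same sign.

* If $X\le\rho^{1/4}$, the second term dominates the error.
* If $X\ge\rho^{1/4}$, then $\kappa-1\ge c(\log\rho)/\rho$, and the first term dominates the error.

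Hence $|\Phi|\ge e^{-C\vartheta\rho}$ on the whole segment.

Use the norm $\|u\|+e^{-\kappa\rho}(|c_1|+|c_2|)$. The two added rows and columns of (13) then have norm at most $e^{C\vartheta\rho}$. Splitting off the rank-one singular part of $(I+GV)^{-1}$ reduces (13) to a $3\times3$ system. By Cramer's rule, the operator in (13) has an inverse of norm at most $e^{C\vartheta\rho}$.

*Comparison with $W$.* Suppose $u=-G(V+W)u$. Then $u_j=u+GW_ju$ solves the Helmholtz equation in the unit ball $\mathbb B_j$ about $x^j$. Put
$$\mathfrak n=\|u\|_{L^2(\mathbb B)}+e^{-\kappa\rho}\sum_j\|u_j\|_{L^2(\mathbb B_j)} .$$
Since $\|W_j\|_\infty\le e^{-1.9\rho}$, we have $\|u-u_j\|_{L^2(\mathbb B_j)}=O(e^{-1.9\rho}\|u_j\|)$. Interior estimates and the moment conditions give, for $|y-x^j|\ge2$,
$$(GW_ju)(y)=\alpha_jG(y,x^j)\,u_j(x^j)+O\big(|\alpha_j|\,e^{\kappa|y-x^j|-\rho}\,\|u_j\|\big).$$

Thus $(u,u_1(x^1),u_2(x^2))$ solves (13) up to an error of norm at most $e^{-\rho/2}\mathfrak n$. Its norm is therefore at most $e^{-\rho/3}\mathfrak n$. Substituting in $u_i=-GVu-GW_ju$, for $j\neq i$, gives $\mathfrak n\le e^{-\rho/4}\mathfrak n$. So $u=0$, and $\lambda$ is not a resonance. ∎

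## 5. Proof of Theorem 1

**Claim.** *Suppose $V$ has no resonances with depth in $[A,A']$, where $A'\ge A$. Let $k$ be given and let $\vartheta=\vartheta(d,k)$. There is a real $W\in C_c^\infty$, vanishing on any given ball and with $\|W\|_{A',k}$ arbitrarily small, such that $V+W$ has no resonances with depth in $[A,(1+\vartheta/4)A']$. The resonances of depth $<A$ move arbitrarily little.*

*Proof.* Choose $h$ with $1+\vartheta/4<h/A'<1+\vartheta/2$ that is not the depth of a zero. By dilation, Lemmas 8 and 9 apply to zeros of any depth $\kappa_0\in(A',h)$. The resulting perturbations are small in $\|\cdot\|_{\kappa_0,k}$, hence in $\|\cdot\|_{A',k}$.

First consider the zeros on the segment $\{-i\kappa:A'\le\kappa\le h\}$. Make them simple by Lemma 3(a). A small enough perturbation does not increase their number, counted with multiplicity. Apply Lemma 9 to the deepest one, with $(1-r)\kappa_0>A'$. This lowers their number and keeps the depths $[A,A']$ free of zeros. After finitely many rounds there are no zeros on the segment.

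Decrease $h$ slightly, if necessary, so that it is again not the depth of a zero. Finitely many zeros have depth in $(A',h)$, and they lie off the imaginary axis. Make them simple by Lemma 3(a). Then delete them, one symmetric pair at a time, by Lemma 8. Each deletion keeps the others simple and off the axis, and creates no new zeros of depth $\le h$. ∎

Apply the Claim repeatedly, starting from $V_0$, with $A_1=A$ and $k_1=k$. Put $A_{j+1}=(1+\vartheta(d,k_j)/4)A_j$. Since $\vartheta$ depends only on $d$ and $k_j$, we can let $k_j$ increase to infinity so slowly that $A_j\to\infty$.

Choose the perturbations $W_j\in C_c^\infty$ to vanish for $|x|\le R$, to satisfy
$$\|W_j\|_{A_j,k_j}<2^{-j}\delta,$$
and to move the resonances of depth $<A$ by less than $2^{-j}\delta$. We may assume that $\delta$ is less than the distance from those resonances of $V_0$ to the line of depth $A$.

The series $W=\sum W_j$ converges in every norm $\|\cdot\|_{A',k'}$. This gives assertion 1.

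It also shows that the determinants of $V_0+W_1+\dots+W_j$ converge locally uniformly on $\mathbb C$ to $D_{V_0+W}\not\equiv0$. The $j$-th determinant has no zeros with depth in $[A,A_{j+1}]$. Hurwitz's theorem now gives assertions 2 and 3. ∎
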